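\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\End}{\mathrm{End}}

\title[Quaternionic hyperbolic lattices]{Quaternionic hyperbolic lattices,\\ property (T) and non-congruence quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every $n\ge 2$, the congruence subgroup property fails for infinitely many commensurability classes of lattices in $\Sp(n,1)$. They include all lattices, cocompact or not, that are defined by Hermitian forms over the Hamilton quaternions with coefficients in a totally real field. To our knowledge, these are the first cases of the rank one part of Serre's conjecture to be proved for groups with Kazhdan's property (T). The new finite quotients are affine groups over finite fields. They come from an action on a supersingular abelian variety that preserves a line bundle of index one.
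\end{abstract}

\maketitle

\section{Introduction}

A classical conjecture of Serre \cite{Serre} predicts that the congruence kernel of an arithmetic lattice in a simply connected simple group is finite in higher rank and infinite in rank one (see \cite{PR} for a survey). When the kernel is finite, the lattice is said to have the \textbf{congruence subgroup property}. For $n\ge 2$, every lattice in $\Sp(n,1)$ is arithmetic \cite{Corlette, GS}. The following case of the conjecture has remained open; see \cite{BaKa} for a recent mention.

\begin{qu}\label{qu:Serre}
Let $n \geq 2$. Does a lattice in $\Sp(n,1)$ have an infinite congruence kernel?
\end{qu}

For real hyperbolic lattices, and for the simplest complex hyperbolic ones, the standard way to confirm the conjecture is to find a subgroup of finite index with infinite abelianization \cite{Serre, Millson, Kazhdan}. Lattices in $\Sp(n,1)$ have property (T) \cite{Kostant}, so they have no such subgroup. They are also superrigid, and this makes it plausible that they behave like lattices of higher rank. On the other hand, the cocompact ones are hyperbolic groups. Lubotzky \cite{Lubotzky} observed that their congruence kernel would be infinite if all hyperbolic groups were residually finite. That hypothesis has now been disproved \cite{OpenAI}.

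Question~\ref{qu:Serre} is part of the broader problem, studied by Caprace--Conder--Kaluba--Witzel \cite{CCKW}, of whether property (T) forces a hyperbolic group to have few finite quotients. In \cite{CCKW} and \cite{CK}, certain hyperbolic Kazhdan triangle groups are shown to have many. The cocompact lattices of $\Sp(n,1)$ are the oldest hyperbolic Kazhdan groups. They are also the natural candidates for residually finite hyperbolic groups whose finite quotients can all be listed. We show that, for the standard examples, the expected list is incomplete.

Let $F$ be a totally real number field, let $B$ be a totally definite quaternion algebra over $F$, and let $V$ be a right $B$-vector space of dimension $n+1$. Let $h$ be a Hermitian form on $V$ that has signature $(n,1)$ at one real place and is positive definite at the others. The unitary group $G=\mathrm U(V,h)$ is a simply connected, absolutely almost simple $F$-group. Its arithmetic subgroups are lattices in $\Sp(n,1)$, cocompact if and only if $F\neq\Q$. Up to commensurability, all lattices arise in this way (see \cite{EK}). We write $C(G)$ for the congruence kernel. Given a prime $p$, we write $B_p$ for the quaternion algebra over $\Q$ ramified exactly at $p$ and $\infty$.

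\begin{thm}\label{thm:main}
Let $n\ge2$, let $F$ be any totally real number field, and assume that $B\cong B_p\otimes_\Q F$ for some prime $p$. Then $C(G)$ is infinite.

More precisely, there is a constant $I$ such that, for every $r \geq 1$, some open subgroup of index at most $I$ in $C(G)$ maps onto $(\Z/p\Z)^r$. In particular $C(G)$ is not topologically finitely generated.
\end{thm}

The case $p=2$ is that of the Hamilton quaternions $F[i,j,k]$. It covers the lattices defined over the Hurwitz integers and over the icosians \cite{EK}. Letting $F$ vary, we obtain the following.

\begin{cor}
For every $n\ge2$, there are infinitely many commensurability classes of cocompact lattices in $\Sp(n,1)$ that fail to have the congruence subgroup property.
\end{cor}

\begin{example}
The matrices in $\GL_{n+1}(\Z[\sqrt2][i,j,k])$ that preserve the form
$$|x_1|^2+\dots+|x_n|^2-\sqrt2\,|x_{n+1}|^2$$
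constitute a hyperbolic Kazhdan group with infinite congruence kernel. In this case $B\cong B_p\otimes F$ for every prime $p$ that does not split in $\Q(\sqrt 2)$, so the theorem applies to all those primes.
\end{example}

Over $\Q$ the proof is quantitative. Although property (T) makes the first Betti numbers vanish, their analogues modulo $p$ grow like a power of the index.

\begin{thm}\label{thm:growth}
Let $n\geq 2$, let $F=\Q$ and $B=B_p$, and let $\Gamma$ be the arithmetic subgroup defined in Section~\ref{sec:standard}. There are $c>0$ and subgroups $\Gamma_i\le\Gamma$ of finite index tending to infinity such that
$$\dim H^1(\Gamma_i,\F_p)\ \ge\ c\,[\Gamma:\Gamma_i]^{1/(2n+3)}.$$
\end{thm}

The construction is short. The algebra $B_p$ acts, up to isogeny, on a supersingular elliptic curve $E$ in characteristic $p$. Hence a lattice defined over $\Q$ acts on a power $A$ of $E$. The Hermitian form corresponds to a line bundle $L$ on $A$, and the signature $(n,1)$ places the cohomology of $L$ in degree one. There is thus a canonical bundle of affine lines over $A$, and the stabilizer of a torsion point acts on the line above it. We prove that this action is not a congruence action by comparing the fixed points of two unipotent subgroups. A cocompact lattice has no unipotent elements. We embed it, by restriction of scalars, in a group defined over $\Q$, and show that the action remains non-congruence on one of its rational conjugates.

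The dictionary between quaternionic Hermitian forms and line bundles on $E^m$ is classical, see \cite{IKO}. Over the complex numbers, with an elliptic curve having complex multiplication, the same construction applies to lattices in $\mathrm U(n,1)$; we think of it as an algebraic counterpart of Kazhdan's theta series \cite{Kazhdan}. Specializing equivariant coherent cohomology classes of abelian varieties at torsion points is an idea that appears in the work of Kings--Sprang \cite{KS}. The section $s-s'$ in Proposition~\ref{prop:cusps} is essentially Kronecker's theta function, viewed as in \cite{BK}. Restriction to rational conjugates of a subgroup is a familiar device for cohomology in characteristic zero \cite{CV}. None of these results is used in our proofs.

Our method does not reach the other quaternion algebras, nor the lattices in $F_4^{(-20)}$. Moreover the quotients we construct are metabelian, so the analogue for these lattices of the main theme of \cite{CCKW} stays open.

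\begin{qu}
Is $C(G)$ infinite when $B$ is ramified at primes of two different residue characteristics? Does some lattice in $\Sp(n,1)$, with $n \geq 2$, have finite simple quotients of arbitrarily large rank?
\end{qu}

Section~\ref{sec:prelim} fixes notation and recalls the results we use. In Section~\ref{sec:affine} we construct the affine actions and prove Theorem~\ref{thm:growth}. Section~\ref{sec:generation} contains a generation property of unitary groups. It is applied in Section~\ref{sec:proof} to prove Theorem~\ref{thm:main}.

\section{Quaternionic unitary groups and their congruence kernel}\label{sec:prelim}

\subsection{The congruence kernel}

Let $\Delta\le G(F)$ be a congruence subgroup. Let $(\Delta(M))_{M\geq 1}$ be a family of normal congruence subgroups of $\Delta$ that is decreasing for divisibility and cofinal among congruence subgroups. The \textbf{congruence kernel} $C(G)$ is the intersection of the closures of the $\Delta(M)$ in the profinite completion $\widehat\Delta$. It does not depend on these choices.

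Let $\Delta^*\le\Delta$ have finite index and let $\alpha$ be a homomorphism from $\Delta^*$ to a finite group. Then $\alpha$ extends to the open subgroup $\widehat{\Delta^*}\le\widehat\Delta$, and compactness gives
\begin{equation}\label{eq:kernel}
\alpha\big(C(G)\cap\widehat{\Delta^*}\big)=\bigcap_M\alpha\big(\Delta^*\cap\Delta(M)\big).
\end{equation}

We shall use weak approximation for simply connected semisimple groups, and strong approximation for simply connected simple groups that are non-compact at some archimedean place \cite[Chapter~7]{PlR}. We shall also use the Hasse--Schilling \textbf{norm theorem}: the reduced norms of the non-zero elements of $B$ are exactly the totally positive elements of $F$ \cite[\S14.7]{Voight}. The only other arithmetic input is the following.

\begin{thm}\label{thm:higher-rank}
Let $H$ be a simply connected, absolutely almost simple, isotropic $\Q$-group, let $r$ be a prime, and let $\Delta$ be a subgroup of finite index in $H(\Z[1/r])$. Then every non-central normal subgroup of $\Delta$ contains a principal congruence subgroup of $H(\Z[1/r])$.
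\end{thm}

Indeed $H$ has $\{\infty,r\}$-rank at least two, so the normal subgroup has finite index by Margulis' theorem \cite[Chapter~VIII]{Margulis}. The $\{\infty,r\}$-congruence kernel is central by \cite{Raghunathan}, hence trivial by \cite[Theorems~2 and~3, \S3.5]{PR}.

\subsection{The standard group over $\Q$}\label{sec:standard}

Fix a prime $p$ and set $k=\overline{\F}_p$. Let $E$ be a supersingular elliptic curve over $k$. The ring $\mathcal O=\End(E)$ is a maximal order in $B_p$, and the conjugation $b\mapsto\bar b$ is the passage to the dual isogeny. For a prime $\ell\ne p$ we have $\mathcal O\otimes\Z_\ell=\End(T_\ell E)$. See \cite[Chapter~42]{Voight}.

For $m\ge3$, consider on the space of columns $B_p^m$ the Hermitian form
$$\bar x_1y_2+\bar x_2y_1+\bar x_3y_3+\dots+\bar x_my_m .$$
It has signature $(m-1,1)$. Let $J$ be its matrix, and let $H$ be its unitary group, defined by $\gamma^\dagger J\gamma=J$, where $\dagger$ is the conjugate transpose. It is an isotropic $\Q$-group, and $H(\R)=\Sp(m-1,1)$ is connected with simple Lie algebra. Set
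$$\Gamma=H(\Q)\cap\GL_m(\mathcal O),\qquad \Gamma(M)=\{\gamma\in\Gamma\mid\gamma\equiv1 \bmod M\}.$$
The group $\Gamma$ is finitely generated. For a prime $\ell \neq p$, let $K_\ell$ be the group of elements of $H(\Q_\ell)\cap\GL_m(\mathcal O\otimes\Z_\ell)$ that are congruent to $1$ modulo $\ell$. It is a compact open pro-$\ell$ subgroup of $H(\Q_\ell)$.

\subsection{Restriction of scalars}\label{sec:res}

Let $(V,h)$ and $G$ be as in Theorem~\ref{thm:main}, with $B=B_p\otimes F$. Then $V$ is a $B_p$-vector space of dimension $m=(n+1)[F:\Q]$, and $h_0=\mathrm{Tr}_{F/\Q}\circ h$ is a $B_p$-valued Hermitian form of signature $(m-1,1)$. Diagonalizing and using the norm theorem, we see that a Hermitian form over $B_p$ is determined by its signature. We may therefore identify $(V,h_0)$ with the standard space above.

In this way $\mathrm{Res}_{F/\Q}G$ becomes a closed $\Q$-subgroup of $H$. For every $g\in H(\Q)$, the groups $gG(F)g^{-1}\cap\Gamma(M)$ form a cofinal family of congruence subgroups of $gG(F)g^{-1}\cong G(F)$. For $F=\Q$ we simply have $G=H$ and $m=n+1$.

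Fix an $h$-orthogonal decomposition $V=V_1\oplus V_2$ over $B$, where $V_1$ has dimension two and $V_2$ is positive definite at all real places. Since $n\ge2$, we have $V_2\neq0$. The decomposition is also $h_0$-orthogonal. Define
\begin{itemize}
\item $G_1=\mathrm U(V_1,h)\le G$, acting trivially on $V_2$;
\item $Z=\mathrm U(V_2,h_0)\le H$, acting trivially on $V_1$.
\end{itemize}
The group $G_1$ is non-compact at one real place, so it satisfies strong approximation. The group $Z(\Q)$ centralizes $G_1(F)$. Its elements are not required to be $F$-linear, and this is what we shall exploit.

\subsection{Finite affine groups}

The group $\Aff(k)=k\rtimes k^\times$ of affine transformations of a line over $k$ is locally finite. Its non-trivial translations have order $p$.

\begin{lem}\label{lem:aff}
Let $Q\le\Aff(k)$ be finite.
\begin{enumerate}
\item[(i)] If $Q\neq1$ contains no non-trivial translation, then $Q$ has a unique fixed point.
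\item[(ii)] A normal subgroup of $Q$ of index prime to $p$ contains all translations of $Q$.
\item[(iii)] If some element of $Q$ has linear part of prime order $\ell$, then every non-trivial normal subgroup of $Q$ consisting of translations has more than $\ell$ elements.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), the group $Q$ embeds in $k^\times$, so it is cyclic, and a generator has a unique fixed point. Assertion (ii) is clear. In (iii), the given element permutes the non-trivial translations in orbits of size $\ell$.
\end{proof}

\section{Affine actions from supersingular abelian varieties}\label{sec:affine}

We use standard facts on line bundles over abelian varieties, for which we refer to \cite{Mumford}.

\subsection{A line bundle of index one}

Let $A=E^m$, so that $\End(A)=M_m(\mathcal O)$ and $\Gamma$ acts on $A$. Let $\Theta=\mathscr O_E(0)$. Let $\pi_i\colon A\to E$ be the projections, and set
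$$L=(\pi_1+\pi_2)^*\Theta\otimes\pi_1^*\Theta^{-1}\otimes\pi_2^*\Theta^{-1}\otimes\bigotimes_{i\ge3}\pi_i^*\Theta .$$
This is a symmetric line bundle. Identify $A$ with its dual $\widehat A$ by the product polarization. Then the dual of an endomorphism $\gamma$ is $\gamma^\dagger$, and the homomorphism $\phi_L\colon A\to\widehat A$ is $J$. In particular $\phi_{\gamma^*L}=\gamma^\dagger J\gamma=\phi_L$ for all $\gamma\in\Gamma$.

Let $W=\{x\in A\mid x_2\ne0\}$ and $W'=\{x\in A\mid x_1\neq0\}$.

\begin{lem}\label{lem:cohomology}
We have $H^0(A,L)=0$ and $\dim H^1(A,L)=1$. The restrictions of $L$ to $W$ and to $W'$ have no cohomology in any degree.
\end{lem}

\begin{proof}
Write $L=P\boxtimes\Theta\boxtimes\dots\boxtimes\Theta$, where $P$ is the Poincar\'e bundle on $E\times E$. For $w\ne0$, the restriction of $P$ to $E\times\{w\}$ is a non-trivial line bundle of degree zero, so it has no cohomology. This proves the assertion on $W$, and the case of $W'$ is symmetric.

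It also shows that, under the second projection $E\times E\to E$, the direct image of $P$ vanishes and the first higher direct image is supported at $0$. As $\chi(P)=-1$, the cohomology of $P$ is one-dimensional and concentrated in degree one. The cohomology of $\Theta$ is one-dimensional and concentrated in degree zero. We conclude by the K\"unneth formula.
\end{proof}

Two symmetric line bundles defining the same homomorphism $A\to\widehat A$ differ by a $2$-torsion point of $\widehat A$. Hence the elements $\gamma\in\Gamma$ with $\gamma^*L\cong L$ form a subgroup of finite index. For each of them there is a unique isomorphism $L\to\gamma^*L$ that is the identity on the fibre at $0$. By uniqueness, these isomorphisms define an action on the total space of $L$, and so on the line $H^1(A,L)$. The resulting character has finite image, because $\Gamma$ is finitely generated and $k^\times$ is a torsion group.

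We fix a normal subgroup $\Gamma^*$ of $\Gamma$, of finite index $I$, that preserves $L$ and acts trivially on $H^1(A,L)$. We do not need it to be a congruence subgroup.

Choose a non-split extension
$$0\longrightarrow L\longrightarrow\mathscr E\longrightarrow\mathscr O_A\longrightarrow0 .$$
Its class in $H^1(A,L)$ is fixed by $\Gamma^*$. Hence the action of each $\gamma\in\Gamma^*$ on $L$ extends to an isomorphism $\mathscr E\to\gamma^*\mathscr E$ inducing the identity on $\mathscr O_A$. This isomorphism is unique, since $H^0(A,L)=0$. Thus $\Gamma^*$ acts on the total space of $\mathscr E$.

Let $\mathscr T\to A$ be the preimage in $\mathscr E$ of the section $1$ of $\mathscr O_A$. It is a $\Gamma^*$-equivariant bundle of affine lines, whose fibre $\mathscr T_x$ is directed by $L_x$. It has no global section.

Let $\ell$ be a prime not dividing $2pI$, and set
$$\Lambda=\Gamma^*\cap\Gamma(\ell).$$
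This group fixes every $x\in A[\ell]$. We obtain homomorphisms
$$\alpha_x\colon\Lambda\to\Aff(\mathscr T_x)\cong\Aff(k),$$
which have finite image since $\Lambda$ is finitely generated. We denote by $\mu_x\colon\Lambda\to k^\times$ the linear part of $\alpha_x$, that is, the action on $L_x$.

\subsection{The linear part}

Let $\mathscr Q$ be the Poincar\'e bundle on $A\times\widehat A$, rigidified along both axes. For $f\in\End(A)$ there is a unique isomorphism
$$\iota_f\colon(f\times1)^*\mathscr Q\to(1\times\widehat f\,)^*\mathscr Q$$
compatible with the rigidifications. At a point $(a,\xi)\in A[\ell]\times\widehat A[\ell]$, the source and target of $\iota_\ell$ are both trivialized, and $\iota_\ell$ is multiplication by an $\ell$-th root of unity $e_\ell(a,\xi)$. This is the Weil pairing. Set
$$e(a,b)=e_\ell(a,\phi_Lb)^{-1}\qquad(a,b\in A[\ell]).$$
The pairing $e$ is alternating and non-degenerate. The $e$-adjoint of $\delta\in M_m(\mathcal O)$ is $J^{-1}\delta^\dagger J$.

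For $x\in A[\ell]$, define
$$\nu_x\colon K_\ell\to k^\times,\qquad \nu_x(1+\ell\delta)=e(\delta x,x)^{1/2},$$
where the square root is taken among the $\ell$-th roots of unity. This is a character of $K_\ell$, and it is trivial on the elements congruent to $1$ modulo $\ell^2$.

\begin{lem}\label{lem:multiplier}
For every $x\in A[\ell]$, the character $\mu_x$ is the restriction of $\nu_x$ to $\Lambda$.
\end{lem}

\begin{proof}
As $L$ is symmetric, we have $L^{\ell^2}\cong[\ell]^*L$ and $L^2\cong(1,\phi_L)^*\mathscr Q$. The first isomorphism is $\Gamma^*$-equivariant, since two isomorphisms of line bundles on $A$ that agree at $0$ are equal. It identifies $L_x^{\otimes\ell^2}$ with $L_0$, so $\mu_x^{\ell^2}=1$. As $\ell$ is odd, it now suffices to prove $\mu_x(\gamma)^2=e(\delta x,x)$ for $\gamma=1+\ell\delta\in\Lambda$.

By uniqueness, $\iota_{ff'}$ is the composite of pullbacks of $\iota_f$ and $\iota_{f'}$. Likewise $\iota_{f+f'}=\iota_f\otimes\iota_{f'}$ under the bilinearity isomorphisms of $\mathscr Q$. Let $\xi=\phi_Lx$. At the point $(x,\xi)$, the first rule shows that $\iota_{\ell\delta}$ is multiplication by $e_\ell(\delta x,\xi)$. The second rule shows that the same is true of $\iota_\gamma=\iota_1\otimes\iota_{\ell\delta}$.

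Now pull back $\iota_\gamma$ along $a\mapsto(a,\phi_L\gamma a)$. Since $\widehat\gamma\phi_L\gamma=\phi_L$, we get an isomorphism $\gamma^*L^2\to L^2$ that is the identity at $0$. It is therefore inverse to the action of $\gamma$ on $L^2$. Evaluating at $x$ gives $\mu_x(\gamma)^{-2}=e_\ell(\delta x,\phi_Lx)$, as required.
\end{proof}

\subsection{The translation part}

In contrast with its linear part, $\alpha_x$ does not vanish on any congruence subgroup.

\begin{prop}\label{prop:cusps}
There is a closed subset $D\subsetneq A$, independent of $\ell$, with the following property. For every $x\in A[\ell]\setminus D$ and every $M\ge1$, the group $\alpha_x(\Lambda\cap\Gamma(M))$ contains a non-trivial translation.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:cohomology}, the bundle $\mathscr T$ has a unique section $s$ over $W$ and a unique section $s'$ over $W'$. They do not agree on $W\cap W'$. Otherwise they would define a section over $W\cup W'$. As the complement of that set has codimension two and $\mathscr E$ is locally free, this section would extend to $A$, which is impossible. Let $D$ be the complement of the non-empty open subset of $W\cap W'$ on which $s\neq s'$.

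Let $x\in A[\ell]\setminus D$, and assume first that $M$ is prime to $\ell$. For $b\in\mathcal O$ with $b+\bar b=0$, the maps
\begin{align*}
u(b)\colon(y_1,y_2,y_3,\dots)&\mapsto(y_1+by_2,\,y_2,\,y_3,\dots),\\
u'(b)\colon(y_1,y_2,y_3,\dots)&\mapsto(y_1,\,y_2+by_1,\,y_3,\dots)
\end{align*}
belong to $\Gamma$. Since $\ell$ is odd, such elements $b$ induce all traceless endomorphisms of $E[\ell]$. Since $x_2\ne0$, we can choose $b$ so that $bx_2$ is not a multiple of $x_2$.

The element $u=u(\ell MIb)=u(\ell Mb)^I$ lies in $\Lambda\cap\Gamma(M)$. By Lemma~\ref{lem:multiplier}, the scalar $\mu_x(u)^{-2}$ is the Weil pairing of $MIbx_2$ and $x_2$ on $E[\ell]$, so $\mu_x(u)\neq1$. Moreover $u$ preserves $W$, hence it preserves the unique section $s$. Therefore $s(x)$ is the unique fixed point of $\alpha_x(u)$.

In the same way we find $u'\in\Lambda\cap\Gamma(M)$ such that $s'(x)$ is the unique fixed point of $\alpha_x(u')$. As $s(x)\ne s'(x)$, these two affine maps do not commute. Their commutator is a non-trivial translation.

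Finally, $\Lambda\cap\Gamma(M\ell^j)$ is a normal subgroup of $\ell$-power index in $\Lambda\cap\Gamma(M)$. So the general case follows from Lemma~\ref{lem:aff}(ii).
\end{proof}

Most torsion points avoid $D$. Indeed, $D$ lies in the zero set of a non-zero section of $\Theta^a\boxtimes\dots\boxtimes\Theta^a$ for some $a$. By induction on $m$, such a section vanishes at no more than $ma|X|^{m-1}$ points of $X^m$, for any finite $X\subset E(k)$. Taking $X=E[\ell]$ gives
\begin{equation}\label{eq:count}
|D\cap A[\ell]|\le ma\,\ell^{2m-2},\qquad\text{whereas}\qquad|A[\ell]|=\ell^{2m}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Here $m=n+1$. Let $\Lambda_2=\Gamma^*\cap\Gamma(\ell^2)$. We have
$$[\Gamma:\Lambda_2]\le I\,|\Sp_{2m}(\Z/\ell^2\Z)|\le I\ell^{2m(2m+1)}.$$
Let $x\in A[\ell]\setminus D$. By Lemma~\ref{lem:multiplier} and Proposition~\ref{prop:cusps}, the restriction of $\alpha_x$ to $\Lambda_2$ is a non-zero homomorphism $c_x\colon\Lambda_2\to L_x\cong k$. It satisfies
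$$c_x(\gamma\lambda\gamma^{-1})=\mu_x(\gamma)\,c_x(\lambda)\qquad(\gamma\in\Lambda,\ \lambda\in\Lambda_2).$$

We claim that $\mu_x$ determines $x$ up to sign. By strong approximation, and because $\ell\nmid I$, the map $1+\ell\delta\mapsto\delta \bmod\ell$ sends $\Lambda$ onto the symplectic Lie algebra of $(A[\ell],e)$. View $e$ as an $\F_\ell$-valued form. For $t\in A[\ell]$, the element $\delta\colon y\mapsto e(t,y)t$ of that Lie algebra satisfies $e(\delta x,x)=e(t,x)^2$. So $\mu_x$ determines the square of the linear form $e(\cdot,x)$, and the claim follows.

Eigenvectors for distinct characters are linearly independent. By \eqref{eq:count}, the space $\mathrm{Hom}(\Lambda_2,k)=H^1(\Lambda_2,\F_p)\otimes k$ therefore has dimension at least $\ell^{2m}/3$ for all large $\ell$. The groups $\Lambda_2$, for $\ell$ tending to infinity, are as required.
\end{proof}

\section{Generating congruence subgroups}\label{sec:generation}

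We return to the groups $G$ and $Z$ of Section~\ref{sec:res}. Fix a prime $\ell\ne p$, and set
$$\Omega=H(\Q)\cap K_\ell .$$
No integrality condition is imposed at the other primes.

\begin{prop}\label{prop:generation}
The subgroup $\Sigma\le\Omega$ generated by $\Omega\cap G(F)$ and $\Omega\cap Z(\Q)$ contains $\Gamma(M)$ for some $M \geq 1$.
\end{prop}

\begin{proof}
For $v\in V$ with $h_0(v,v)>0$, let $R_v\le H$ be the pointwise stabilizer of the $h_0$-orthogonal complement of $vB_p$. This is the group of quaternionic reflections in $v$, and it is isomorphic to the norm one group of $B_p$. Call $v$ \textbf{good} if $\Omega\cap R_v(\Q)\le\Sigma$.

The set of good vectors is $\Sigma$-invariant. It contains all non-zero vectors $v\in V_2$, since $R_v\le Z$ for these. Fix a non-zero $v_0\in V_2$.

\smallskip
\emph{Step 1. There are neighbourhoods $\mathcal N_\infty$ of $v_0$ in $V\otimes\R$ and $\mathcal N_\ell$ of $v_0$ in $V\otimes\Q_\ell$ such that every $v\in V$ lying in both is good.}

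Let $\mathcal N_\infty$ be the set of $v$ such that $h(v,v)$ is totally positive. Write $F_\ell=F\otimes\Q_\ell$, and let
$$\mathcal N_\ell=\{\kappa v_0\beta\mid\kappa\in G(F_\ell)\cap K_\ell,\ \beta\in(B\otimes\Q_\ell)^\times\}.$$
We have $\mathrm{Lie}(G)v_0+v_0B=V$. So the map $(\kappa,\beta)\mapsto\kappa v_0\beta$ is a submersion at $(1,1)$, and $\mathcal N_\ell$ is a neighbourhood of $v_0$.

Let $v\in V$ lie in both sets, and write $v=\kappa v_0\beta$ as above. By the norm theorem, the line $v_0B$ contains a vector of the same $h$-length as $v$. By Witt's theorem, some $\gamma\in G(F)$ maps $v_0B$ to $vB$.

Let $S\le G$ be the stabilizer of the line $v_0B$. It is a product of two quaternionic unitary groups, and $\gamma^{-1}\kappa\in S(F_\ell)$. By weak approximation, there is $\sigma\in S(F)$ so close to $\gamma^{-1}\kappa$ that $\gamma\sigma\in K_\ell$. Then $\gamma\sigma\in\Sigma$ and $(\gamma\sigma)^{-1}v\in v_0B\subseteq V_2$. Hence $v$ is good.

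\smallskip
Choose an open subgroup $K'\le K_\ell$ with $K'v_0\subseteq\mathcal N_\ell$, and set $\Omega'=H(\Q)\cap K'$. Let $N$ be the group generated by the subgroups $\Omega'\cap R_v(\Q)$, where $v$ runs over the good vectors in the orbit $\Omega'v_0$. Thus $N\le\Sigma\cap\Omega'$.

\smallskip
\emph{Step 2. The group $N$ is dense in $H(\R)$.}

By weak approximation, $\Omega'$ is dense in $H(\R)$ and $\Omega'\cap R_v(\Q)$ is dense in $R_v(\R)$. By Step~1, the vector $gv_0$ is good whenever $g\in\Omega'$ is close to $1$ in $H(\R)$. Hence the closure of $N$ contains $gR_{v_0}(\R)g^{-1}$ for all $g$ in a neighbourhood of $1$ in $H(\R)$.

Fix a non-zero element $X$ of the Lie algebra of $R_{v_0}(\R)$. The Lie algebra of the closure of $N$ contains $\mathrm{Ad}(g)X$ for all $g$ near $1$. Since $H(\R)$ is connected and $\mathrm{Ad}$ is analytic, it contains $\mathrm{Ad}(g)X$ for all $g\in H(\R)$. These vectors span a non-zero ideal, which is the whole Lie algebra by simplicity.

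\smallskip
\emph{Step 3. The group $N$ is normal in $\Omega'$.}

Let $v\in\Omega'v_0$. By Step~2, there is $\rho\in N$ with $\rho v\in\mathcal N_\infty$. We also have $\rho v\in\Omega'v_0\subseteq\mathcal N_\ell$. So $\rho v$ is good by Step~1, and hence $v$ is good. It follows that $N$ is generated by all the $\Omega'$-conjugates of $\Omega'\cap R_{v_0}(\Q)$.

\smallskip
\emph{Step 4. Conclusion.}

Let $r\ne\ell$ be a prime and set $\Delta=\Omega'\cap H(\Z[1/r])$. This group has finite index in $H(\Z[1/r])$, and $N\cap\Delta$ is normal in it. Take a non-central element $\rho\in N$. The group $\Delta\cap\rho^{-1}\Delta\rho$ has finite index in $\Delta$, so it is Zariski dense in $H$. For $\gamma$ in that group, the commutator $\rho\gamma\rho^{-1}\gamma^{-1}$ lies in $N\cap\Delta$. By Zariski density and the connectedness of $H$, these commutators are not all central. Theorem~\ref{thm:higher-rank} now shows that $N\cap \Delta$ contains a principal congruence subgroup of $H(\Z[1/r])$, hence some $\Gamma(M)$.
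\end{proof}

\section{Restricting the affine actions}\label{sec:proof}

\subsection{Choice of a torsion point}

Fix a non-zero element $\delta_0$ of the Lie algebra of $G_1$ whose matrix lies in $M_m(\mathcal O)$. Let $\ell$ be a large prime. In particular, we assume that $\ell\nmid 2pI$ and that $\delta_0$ acts non-trivially on $A[\ell]$.

The $e$-adjoint of $\delta_0$ is $-\delta_0$. Hence $(a,b)\mapsto e(\delta_0a,b)$ is a non-zero symmetric bilinear form on $A[\ell]\cong\F_\ell^{2m}$. The associated quadratic form vanishes at no more than $2\ell^{2m-1}$ points. By \eqref{eq:count}, for every sufficiently large $\ell$ we can choose
$$x\in A[\ell]\setminus D\qquad\text{with}\qquad e(\delta_0x,x)\neq1 .$$
We fix such a point and write $\alpha,\mu,\nu$ for $\alpha_x,\mu_x,\nu_x$. Note that $\Lambda\le\Omega$. For $g\in\Omega$ and $M\ge1$, set
$$\Lambda_g(M)=gG(F)g^{-1}\cap\Lambda\cap\Gamma(M).$$

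\begin{lem}\label{lem:nontrivial}
Let $g\in\Omega$ and let $M$ be prime to $\ell$. Then $\mu$ is non-trivial on $gG_1(F)g^{-1}\cap\Lambda\cap\Gamma(M)$.
\end{lem}

\begin{proof}
The element $\kappa=\exp(\ell\delta_0)$ lies in $G_1(F\otimes\Q_\ell)\cap K_\ell$ and is congruent to $1+\ell\delta_0$ modulo $\ell^2$. So $\nu(\kappa)\ne1$. By strong approximation for $G_1$, there is $\gamma\in G_1(F)$ with the following two properties:
\begin{itemize}
\item $\gamma$ lies in $K_\ell$ and is congruent to $\kappa$ modulo $\ell^2$;
\item at every prime other than $\ell$, the element $g\gamma g^{-1}$ is integral and congruent to $1$ modulo $M$.
\end{itemize}
As $g\in K_\ell$, we get $g\gamma g^{-1}\in\Gamma(\ell M)$ and $\nu(g\gamma g^{-1})=\nu(\kappa)$. The $I$-th power of $g\gamma g^{-1}$ lies in $\Gamma^*$. By Lemma~\ref{lem:multiplier}, its image under $\mu$ is $\nu(\kappa)^I\neq1$.
\end{proof}

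\subsection{Propagation of a fixed point}

\begin{prop}\label{prop:restriction}
There exists $g\in\Omega$ such that, for every $M\geq 1$, the group $\alpha(\Lambda_g(M))$ contains a non-trivial translation.
\end{prop}

\begin{proof}
Suppose not. Then for each $g\in\Omega$ there is an integer $M_g$ such that $\alpha(\Lambda_g(M_g))$ contains no non-trivial translation. For $M$ prime to $\ell$, the group $\Lambda_g(M\ell^j)$ is normal of $\ell$-power index in $\Lambda_g(M)$. By Lemma~\ref{lem:aff}(ii), we may therefore take $M_g$ prime to $\ell$.

Let $M$ be a multiple of $M_g$ that is prime to $\ell$. The group $\alpha(\Lambda_g(M))$ is non-trivial by Lemma~\ref{lem:nontrivial}. By Lemma~\ref{lem:aff}(i), it has a unique fixed point
$$t_g\in\mathscr T_x .$$
This point does not depend on $M$, because $\Lambda_g(M)\le\Lambda_g(M_g)$. The map $g\mapsto t_g$ has the following three properties, for every $g \in \Omega$.

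\smallskip
(a) \emph{If $\gamma\in\Lambda$, then $t_{\gamma g}=\alpha(\gamma)t_g$.} Indeed, $\Lambda_{\gamma g}(M)=\gamma\Lambda_g(M)\gamma^{-1}$.

\smallskip
(b) \emph{If $\rho\in\Omega\cap G(F)$, then $t_{g\rho}=t_g$.} Indeed, $\Lambda_{g\rho}(M)=\Lambda_g(M)$.

\smallskip
(c) \emph{If $\rho\in\Omega\cap Z(\Q)$, then $t_{g\rho}=t_g$.} Let $M=M_gM_{g\rho}$. As $\rho$ centralizes $G_1(F)$, both $\Lambda_g(M)$ and $\Lambda_{g\rho}(M)$ contain $gG_1(F)g^{-1}\cap\Lambda\cap\Gamma(M)$. By Lemma~\ref{lem:nontrivial}, this common subgroup contains an element with non-trivial linear part. That element fixes both $t_g$ and $t_{g\rho}$, so the two points are equal.

\smallskip
By (b) and (c), we have $t_\rho=t_1$ for every $\rho$ in the group $\Sigma$ of Proposition~\ref{prop:generation}. That group contains some $\Gamma(M)$. For $\gamma\in\Lambda\cap\Gamma(M)$, property (a) now gives
$$\alpha(\gamma)t_1=t_\gamma=t_1 .$$
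So $\alpha(\Lambda\cap\Gamma(M))$ has a fixed point. This contradicts Proposition~\ref{prop:cusps}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell$ be a large prime, and let $x$ and $g$ be as above. Identify $G(F)$ with $gG(F)g^{-1}$. Consider the congruence subgroup $\Delta=gG(F)g^{-1}\cap\Gamma(\ell)$ and its subgroup $\Delta^*=\Delta\cap\Gamma^*=\Lambda_g(1)$, which has index at most $I$. Then $C^*=C(G)\cap\widehat{\Delta^*}$ is an open subgroup of index at most $I$ in $C(G)$. By \eqref{eq:kernel},
$$T:=\alpha(C^*)=\bigcap_M\alpha(\Lambda_g(M)).$$

The finite groups $\alpha(\Lambda_g(M))$ decrease with respect to divisibility, so $T$ is equal to one of them. It is non-trivial by Proposition~\ref{prop:restriction}. It consists of translations, since $\mu$ is trivial on $\Lambda\cap\Gamma(\ell^2)$. Hence $T$ is an elementary abelian $p$-group.

The group $T$ is normal in $\alpha(\Delta^*)$. By Lemma~\ref{lem:nontrivial}, the latter contains an element whose linear part has order $\ell$. Lemma~\ref{lem:aff}(iii) yields $|T|>\ell$.

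The index $I$ does not depend on $\ell$, and $\ell$ can be taken arbitrarily large. So for every $r$, an open subgroup of index at most $I$ in $C(G)$ maps onto $(\Z/p\Z)^r$. In particular $C(G)$ is infinite. By Schreier's index formula, it is not topologically finitely generated.
\end{proof}

\end{document}
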